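\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\bf Weak$^*$ derived sets and the completeness problem for inductive limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} A convex set in the dual of a Banach space is weak$^*$ closed as soon as it equals its weak$^*$ derived set. We show that this can fail, even for a hyperplane, in the dual of a regular inductive limit of Banach spaces. Equivalently, a regular (LB)-space need not be complete, which answers a question going back to Grothendieck. In fact regularity, sequential completeness, quasi-completeness and completeness are four different properties of (LF)-spaces. We also construct a complete (LB)-space $Z$ such that $C(K,Z)$ is not bornological for any infinite compact $K$. The examples rest on the phenomenon discovered by Mazurkiewicz and Banach, and we prove that every incomplete regular (LB)-space involves it.

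\section{Introduction}

Let $E$ be a Hausdorff locally convex space over $\K=\mathbb{R}$ or $\mathbb{C}$, with dual $E^*$. Write $\overline{A}^{\,*}$ for the weak$^*$ closure of $A\subset E^*$. The \emph{weak$^*$ derived set} of $A$ is
\[
A^{(1)}=\bigcup_U\overline{A\cap U^\circ}^{\,*},
\]
where $U$ runs over the neighborhoods of zero in $E$ and $U^\circ$ is the polar of $U$. For a Banach space, $A^{(1)}$ consists of the weak$^*$ limits of bounded nets from $A$.

Mazurkiewicz \cite{Maz30} found a total (that is, weak$^*$ dense) subspace $A\subset c_0^*$ with $A^{(1)}\ne c_0^*$, and Banach \cite[Annexe]{Ban32} iterated the operation transfinitely. The dual of a Banach space $X$ contains a subspace with $A^{(1)}\neq\overline{A}^{\,*}$ precisely when $X$ is not quasi-reflexive, that is, when $\dim X^{**}/X=\infty$ \cite{DL72}. For separable $X$ of this kind, the iteration can take any countable successor number of steps \cite{Ost87}. Ostrovskii \cite{Ost21}, continuing work of Silber \cite{Sil21}, proved the same for convex sets in the dual of every nonreflexive space. Subspaces with long chains of derived sets are also an established source of examples in the theory of Fr\'echet spaces \cite{BDH86,Mos90}.

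These results measure how long it takes to reach the weak$^*$ closure. That the closure is reached at all is the Krein--\v Smulian theorem: a convex set with $A^{(1)}=A$ is weak$^*$ closed. For a general space $E$, the hyperplane case of this statement is equivalent to the completeness of $E$ \cite[\S21.9]{Kot69}. In particular, by Grothendieck's completeness theorem, the completion $\widehat E$ consists of the linear functionals on $E^*$ that are weak$^*$ continuous on equicontinuous sets, and it carries the topology of uniform convergence on these sets. So the kernel of any $\xi\in\widehat E\setminus E$ is a weak$^*$ dense hyperplane with $A^{(1)}=A$. We ask whether this can happen in well-behaved countable unions of Banach spaces.

Let $E_1\subset E_2\subset\cdots$ be Fr\'echet spaces with continuous inclusions. Their \emph{inductive limit} $E=\ind E_n$ is the union, with the topology generated by all seminorms that are continuous on every \emph{step} $E_n$. If $E$ is Hausdorff, it is called an \emph{(LF)-space}, and an \emph{(LB)-space} when the steps are Banach spaces. It is \emph{regular} if each bounded subset of $E$ is contained and bounded in some step. For (LF)-spaces,
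\begin{equation}\label{E:Chain}
\text{complete}\Rightarrow\text{quasi-complete}\Rightarrow\text{sequentially complete}\Rightarrow\text{regular},
\end{equation}
where quasi-complete means that closed bounded sets are complete.

K\"othe's classical incomplete (LB)-space \cite[\S31.6]{Kot69} is not regular. The question whether the implications in \eqref{E:Chain} can be reversed goes back to Grothendieck \cite{Gro54}. Its best known form is: \emph{is every regular (LB)-space complete?} See \cite{Bie88,PB87,Wen03}. Completeness is known for:
\begin{itemize}
\item strict inductive limits \cite{DS49}, and more generally acyclic ones (see \cite{Wen03});
\item (LB)-spaces in which the unit balls of the steps are compact for a Hausdorff locally convex topology on the union \cite{Muj84};
\item regular (LF)-spaces of K\"othe type \cite{Vog92} and regular (LB)-spaces of Moscatelli type \cite{BD89};
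\item regular (LF)-spaces with Montel steps \cite{Wen96}.
\end{itemize}
Answers in both directions have been asserted in print. A regular (LB)-space that is not quasi-complete was announced in \cite{KM93}, and \cite{Kuc01} states that regular (LF)-spaces are sequentially complete. The later literature continues to treat the problem as open. The latest account that we have been able to take into consideration is \cite{Weg25}. We use neither \cite{KM93} nor \cite{Kuc01}, and part (1) of our main result disproves the statement of \cite{Kuc01}.

\begin{theorem}\label{T:Main}
None of the implications in \eqref{E:Chain} can be reversed. There exist
\begin{enumerate}[{\bf (1)}]
\item a regular (LB)-space that is not sequentially complete;
\item a sequentially complete (LB)-space that is not quasi-complete;
\item a reflexive, hence quasi-complete, (LF)-space that is not complete, and whose steps are closed subspaces of countable products of Hilbert spaces.
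\end{enumerate}
The spaces in {\bf (1)} and {\bf (2)} have codimension one in their completions, and these completions are not bornological. In all three cases the dual contains a weak$^*$ dense hyperplane $A$ with $A^{(1)}=A$.
\end{theorem}

Thus the completion of an (LB)-space need not be an (LB)-space. A related problem of Bierstedt and Schmets asks whether the space $C(K,Z)$ of continuous functions from a compact space to an (LB)-space, with the topology of uniform convergence, is bornological; see \cite{Sch83,DD93,FW08}. The answer is again negative.

\begin{theorem}\label{T:CK}
There is a complete (LB)-space $Z$ with separable reflexive steps such that $C(K,Z)$ is not bornological for any infinite compact Hausdorff space $K$.
\end{theorem}

Dierolf and Doma\'nski \cite{DD93} asked whether every operator between complete (LB)-spaces that maps bounded sets to relatively compact sets factors through a Montel (LB)-space. They proved that this would make $C(\beta\N,Z)$ bornological for every complete (LB)-space $Z$. So Theorem \ref{T:CK} answers their question in the negative as well.

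Our last result locates the Mazurkiewicz phenomenon in every incomplete regular (LB)-space.

\begin{theorem}\label{T:Positive}
Let $E=\ind E_n$ be a regular (LB)-space. Suppose that each quotient $E_n^{**}/E_n$ is quasi-reflexive; equivalently, that $A^{(1)}=\overline{A}^{\,*}$ for every subspace $A$ of its dual. Then $E$ is complete.
\end{theorem}

The (LB) examples in Theorem \ref{T:Main} start from a non-Hausdorff inductive limit $Y$ of Banach spaces; such limits are classical \cite{Mak63}. We write $Y=G/E$ with $G$ complete, so that $E$ is regular and not closed in $G$. The difficulty is that the inductive topology of $E$ may be finer than the topology induced by $G$. We force the two to agree by building $G$ from finite-dimensional blocks, among which each finitely supported vector is repeated infinitely often. This use of blocks is modeled on the James--Lindenstrauss construction in the form given by Bellenot \cite{Lin71,Bel82}. Weakening the norm one row at a time is the device behind spaces of Moscatelli type \cite{BD89}.

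The three theorems are proved in Sections \ref{S:Main}, \ref{S:CK} and \ref{S:Positive}.

\section{Rows and blocks}\label{S:Rows}

Consider pairs $x=(s,r)$ of scalar matrices $s=(s_{ji})$ and $r=(r_{ji})$, where $j,i\in\N$ and $j$ is the row. Let $a_{ji}$ be the pair whose only nonzero entry is $s_{ji}=1$, and $u_{ji}$ the pair whose only nonzero entry is $r_{ji}=1$. Put
\[
F_p=\operatorname{span}\{a_{ji},u_{ji}:j,i\le p\},\qquad \Phi=\bigcup_pF_p .
\]
Let $P_n$ be the Banach space of pairs for which
\[
\|x\|_n=\sum_{j,i}\frac{|s_{ji}|}{j}+\sum_{j\le n}\sum_i\frac{|r_{ji}|}{i}+\sum_{j>n}\sum_i|r_{ji}|
\]
is finite. These norms decrease with $n$. We write $\dist_n$ for the distance in $P_n$. The functionals
\[
z_{ji}(x)=s_{ji}-r_{ji},\qquad \lambda_n(x)=\sum_{j\le n}\sum_is_{ji}+\sum_{j>n}\sum_ir_{ji}
\]
are continuous on $P_n$, and $|\lambda_n(x)|\le n\|x\|_n$. Set
\[
L=\Big\{(s,s):\sum_{j,i}|s_{ji}|<\infty,\ \sum_{j,i}s_{ji}=0\Big\},\qquad R_p=L\cap F_p,\qquad R=L\cap\Phi .
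\]
Note that $R_1=\{0\}$. Finally, let $w=a_{11}+u_{11}$ and $c_{ji}=w-a_{ji}-u_{ji}$. Everything below depends on the relations
\begin{equation}\label{E:Key}
w=a_{ji}+u_{ji}+c_{ji},\qquad \|a_{ji}\|_1=\frac1j,\qquad \|u_{ji}\|_j=\frac1i,\qquad c_{ji}\in R_{\max(j,i)}.
\end{equation}

\begin{lemma}\label{L:L}
For every $n$, the space $L$ is closed in $P_n$ and $R$ is dense in $L$. Moreover $\lambda_n$ vanishes on $L$, $\lambda_n(w)=1$, and the common kernel of the functionals $z_{ji}$ in $P_n$ is $L\oplus\K w$.
\end{lemma}

\begin{proof}
The common kernel consists of the pairs $(s,s)\in P_n$. For such pairs
\[
\frac1n\sum_{j,i}|s_{ji}|\le\|(s,s)\|_n\le2\sum_{j,i}|s_{ji}| .
\]
Hence this kernel is a copy of $\ell_1(\N^2)$, on which $\lambda_n$ is the sum of the entries. All the assertions follow.
\end{proof}

Let $Y_n=P_n/L$. Since $L$ does not depend on $n$, these Banach spaces form an \emph{increasing} sequence with contractive inclusions. Denote the quotient map by $Q$, and put $y=Qw\ne0$. The functionals $z_{ji}$ and $\lambda_n$ pass to $Y_n$. The common kernel of the $z_{ji}$ there is $\K y$, and $\lambda_n(y)=1$.

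\begin{remark}
Let $\Gamma_j\subset Y_1^*$ consist of the restrictions of elements of $Y_j^*$. Each $\Gamma_j$ is total. Letting $i\to\infty$ in \eqref{E:Key} gives $|f(y)|\le\|f\|/j$ for $f\in\Gamma_j$. Total subspaces that norm worse and worse are the ingredients of Mazurkiewicz's example, where they occupy different summands. Here they are nested and share the vector $y$. Their intersection annihilates $y$, so $\ind Y_n$ is not Hausdorff.
\end{remark}

We now turn to blocks. Fix a countable set $I$ and positive integers $p_k$, $k\in I$, and let $\Pi=\prod_{k\in I}F_{p_k}$. The components $d_k$ of $d\in\Pi$ are its \emph{blocks}, and their entries are written $s_{kji}$, $r_{kji}$. For $x\in F_{p_k}$, let $x^{[k]}\in\Pi$ have $k$th block $x$ and all other blocks zero. For finite $S\subset I$, let $\pi_S$ replace the blocks outside $S$ by zero. In all inductive limits contained in $\Pi$ that we consider, the maps $d\mapsto d_k$ are continuous, so these limits are Hausdorff.

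\begin{lemma}\label{L:Hump}
Let $G=\ind G_n\subset\Pi$ be an (LF)-space on which the maps $d\mapsto d_k$ are continuous. Let $\rho_m:\Pi\to[0,\infty]$ be seminorms that are finite on finitely supported elements and satisfy $\rho_m(d)=\sup_S\rho_m(\pi_Sd)$. Suppose that, for every $N$, the function $\sup_{m\ge N}\rho_m$ is a continuous seminorm on $G_N$.
\begin{enumerate}[{\bf (1)}]
\item If $B$ is bounded in $G$, then some $\rho_m$ is bounded on $B$.
\item If a sequence $d^\nu$ tends to zero in $G$, then $\lim_m\limsup_\nu\rho_m(d^\nu)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any finite sets $S_m$, the function $\rho=\sup_m\rho_m\circ\pi_{S_m}$ is a continuous seminorm on $G$. Indeed, on $G_N$ the terms with $m\ge N$ are dominated by $\sup_{m\ge N}\rho_m$, and the remaining terms depend on finitely many blocks.

If (1) fails, choose $d^m\in B$ and $S_m$ with $\rho_m(\pi_{S_m}d^m)>m$. Then $\rho$ is unbounded on $B$, a contradiction. If (2) fails, there is $\ep>0$ such that, for infinitely many $m$, we can choose $\nu_m\ge m$ and $S_m$ with $\rho_m(\pi_{S_m}d^{\nu_m})>\ep$. Put $S_m=\emptyset$ for the other $m$. Then $\rho(d^\nu)$ does not tend to zero, again a contradiction.
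\end{proof}

Suppose that each $F_{p_k}$ carries norms $\|\cdot\|_{1,k}\ge\|\cdot\|_{2,k}\ge\cdots$, and let $t\in\{1,2\}$. The \emph{$\ell_t$ block sum} is the inductive limit of the Banach spaces
\[
G_n=\Big\{d\in\Pi:\ |d|_n=\Big(\sum_k\|d_k\|_{n,k}^t\Big)^{1/t}<\infty\Big\}.
\]
The next lemma also follows from \cite{Muj84}; we include a proof.

\begin{lemma}\label{L:Sum}
A block sum $G$ is regular and complete.
\end{lemma}

\begin{proof}
Regularity is Lemma \ref{L:Hump}(1) with $\rho_m=|\cdot|_m$. The sets
\begin{equation}\label{E:Nbhd}
V=\bigcup_N\Big\{\sum_{n\le N}d^n:\ |d^n|_n<\delta_n\Big\},\qquad\delta_n>0,
\end{equation}
form a base of neighborhoods of zero. The gauge $\rho$ of such a set satisfies $\rho\circ\pi_S\le\rho$.

A Cauchy net $(d^\nu)$ converges blockwise to some $d\in\Pi$. Given $\rho$, choose $\nu_0$ with $\rho(d^\nu-d^{\nu'})\le1$ for $\nu,\nu'\ge\nu_0$. Passing to the limit in $\nu'$, we get $\rho(\pi_S(d^\nu-d))\le1$ for all finite $S$ and all $\nu\ge\nu_0$. Hence the set of all $\pi_Sd$ is bounded in $G$. By regularity it is bounded in some $G_n$, and so $d\in G_n$. As $S$ increases, $\pi_S(d^\nu-d)$ tends to $d^\nu-d$ in some step. Therefore $\rho(d^\nu-d)\le1$ for $\nu\ge\nu_0$.
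\end{proof}

\section{Construction of the inductive limits}\label{S:Constr}

\subsection{Two systems of norms}\label{S:Systems}

Each system comes with a filter $\F$ on $I$ along which $p_k\to\infty$.

\medskip\noindent{\bf System I.} Let $I=\N$ and $p_k=k$, and let $\F$ be the cofinite filter. For $x\in F_k$ put
\[
\|x\|_{n,k}=\max\big\{\dist_n(x,R_{\min(n,k)}),\ \|x\|_n/k\big\}.
\]

\noindent{\bf System II.} Let $I=\N^2$, and $p_k=p$ for $k=(p,q)$. Let $\F$ be the Arens filter, generated by the sets $\{(p,q):p\ge p_0,\ q\ge h(p)\}$ with $p_0\in\N$ and $h:\N\to\N$. For $x\in F_p$ put
\[
\|x\|_{n,k}=
\begin{cases}
\|x\|_n,&n<p,\\
\max\{\dist_n(x,R_p),\ \|x\|_n/q\},&n\ge p.
\end{cases}
\]

In both systems the norms decrease with $n$, and
\begin{equation}\label{E:Between}
\|Qx\|_{Y_n}\le\|x\|_{n,k}\le\|x\|_n .
\end{equation}

\begin{lemma}\label{L:Null}
Consider the $\ell_1$ or $\ell_2$ block sum of either system.
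\begin{enumerate}[{\bf (1)}]
\item Let $c\in R$, and let $(\delta_n)$ be positive numbers. For all $k$ in some member of $\F$, we have $c\in F_{p_k}$ and $|c^{[k]}|_n<\delta_n$ for some $n$.
\item The vectors $w^{[k]}$ tend to zero along $\F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $c\in R_m$. In System I, $|c^{[k]}|_m=\|c\|_m/k$ for $k\ge m$. In System II, $|c^{[k]}|_p=\|c\|_p/q$ for $k=(p,q)$ with $p\ge m$.

(2) Let $U$ be an absolutely convex neighborhood of zero. Choose $\delta_n>0$ so that $|d|_n<\delta_n$ implies $d\in U$. Take $j>1/\delta_1$, and then $i>1/\delta_j$. By \eqref{E:Key}, \eqref{E:Between} and (1), the vectors $a_{ji}^{[k]}$, $u_{ji}^{[k]}$ and $c_{ji}^{[k]}$ lie in $U$ for all $k$ in some member of $\F$. For these $k$ we have $w^{[k]}\in3U$.
\end{proof}

\subsection{The (LB)-spaces}

Let $G=\ind G_n$ be the $\ell_1$ block sum of either system. By \eqref{E:Between},
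\[
\sigma d=\sum_kQd_k
\]
defines a contraction from $G_n$ to $Y_n$ for every $n$. These contractions agree, and so define a map from $G$ to $\bigcup_nY_n$. Put
\[
E_n=G_n\cap\ker\sigma,\qquad E=\ind E_n,\qquad H=\sigma^{-1}(\K y).
\]
Because $Y_n$ is a subspace of every later $Y_m$, the space $E_n$ is the kernel of $\sigma:G_n\to Y_n$, and is therefore a Banach space. We give $H$ the topology induced by $G$, and define a linear functional $\lambda$ on $H$ by $\sigma d=\lambda(d)y$. As a vector space, $E$ is the kernel of $\lambda$. For $d\in H\cap G_n$,
\begin{equation}\label{E:Lambda}
\lambda(d)=\lambda_n(\sigma d)=\sum_k\lambda_n(d_k),\qquad|\lambda(d)|\le n|d|_n .
\end{equation}

\subsection{The (LF)-space}

We use the index set, blocks and filter of System II, but not its norms. For $k=(p,q)$ let $\omega_k=2^{p+q}$. For $d\in\Pi$ write $z_{kji}=s_{kji}-r_{kji}$ and $\tau_k=\sum_{j,i}s_{kji}$, and define seminorms with values in $[0,\infty]$ by
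\[
\alpha_{n,j}(d)^2=\sum_{k:\,p_k>n}\sum_i\omega_k^2|s_{kji}|^2,\qquad
\beta_{ji}(d)^2=\sum_k\omega_k^2|z_{kji}|^2,\qquad
\gamma_p(d)^2=\sum_{k:\,p_k=p}\omega_k^2|\tau_k|^2 .
\]
Let $\cG_n$ consist of those $d\in\Pi$ for which
\begin{itemize}
\item $r_{kji}=0$ whenever $j>n$;
\item $\alpha_{n,j}(d)$, $\beta_{ji}(d)$ and $\gamma_p(d)$ are finite for all $j,i,p$.
\end{itemize}
Its topology is generated by these seminorms and by the maps $d\mapsto d_k$. Thus $\cG_n$ is isomorphic to a closed subspace of a countable product of Hilbert spaces. Since $\alpha_{n+1,j}\le\alpha_{n,j}$, the inclusions $\cG_n\subset\cG_{n+1}$ are continuous. Put $\cG=\ind\cG_n$. The seminorms $\beta_{ji}$ and $\gamma_p$ are continuous on $\cG$.

We have $\sum_kp_k\omega_k^{-2}<1$, and $s_{kji}=0$ for $i>p_k$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{E:CS}
\sum_{k:\,p_k>n}\sum_i|s_{kji}|\le\alpha_{n,j}(d),\qquad\sum_k|z_{kji}|\le\beta_{ji}(d),\qquad\sum_{k:\,p_k=p}|\tau_k|\le\gamma_p(d).
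\end{equation}
For $d\in\cG_n$ we have $\lambda_n(d_k)=\sum_{j\le n}\sum_is_{kji}$, which equals $\tau_k$ if $p_k\le n$. Hence
\[
\zeta_{ji}(d)=\sum_kz_{kji},\qquad\mu_n(d)=\sum_k\lambda_n(d_k)
\]
are continuous functionals on $\cG_n$. Define closed subspaces
\[
\cE_n=\{d\in\cG_n:\ \mu_n(d)=0\text{ and }\zeta_{ji}(d)=0\text{ for all }j,i\}.
\]

Let $d\in\cG_n$ and $m>n$. In a row $j>n$ we have $s_{kji}=z_{kji}$, and nonzero entries occur only when $p_k>n$. By \eqref{E:CS}, such a row is absolutely summable over $k$ and $i$. Consequently
\[
\mu_m(d)-\mu_n(d)=\sum_{n<j\le m}\sum_i\zeta_{ji}(d),
\]
and therefore
\begin{equation}\label{E:Steps}
\cE_m\cap\cG_n=\cE_n\qquad(m\ge n).
\end{equation}
Put $\cE=\ind\cE_n$.

\section{Proof of Theorem \ref{T:Main}}\label{S:Main}

We prove the following statements. The first three hold for both systems.
\begin{enumerate}[{\bf (A)}]
\item The space $E$ is regular.
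\item The inductive topology of $E$ is the topology induced by $G$.
\item The completion of $E$ is $H$, and $H$ is not bornological. The space $E$ is not quasi-complete. For System I it is not sequentially complete.
\item For System II, the space $E$ is sequentially complete.
\item The space $\cE$ is regular and reflexive.
\item The space $\cE$ is not complete.
\end{enumerate}

\subsection{Proof of item (A)}

A bounded subset of $E$ is bounded in $G$. By Lemma \ref{L:Sum} it is contained and bounded in some $G_n$. It lies in $\ker\sigma$, so it is a bounded subset of $E_n$.

\subsection{Proof of item (B)}

The inclusion $E\to G$ is continuous. Conversely, let $U$ be an absolutely convex neighborhood of zero in $E$. Choose $\delta_n>0$ such that
\begin{equation}\label{E:Delta}
d\in E_n,\quad|d|_n<2\delta_n\quad\Longrightarrow\quad d\in2^{-n}U .
\end{equation}
We show that the corresponding set $V$ in \eqref{E:Nbhd} satisfies $V\cap E\subset2U$.

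Let $x=\sum_{n\le N}d^n\in E$ with $|d^n|_n<\delta_n$. Choose a finite set $S$ with $|x-\pi_Sx|_{N+1}<\delta_{N+1}$. Replace each $d^n$ by $\pi_Sd^n$, and add the term $d^{N+1}=x-\pi_Sx$. We now have
\[
x=\sum_{n\le N+1}d^n,\qquad|d^n|_n<\delta_n,\qquad\sigma d^n\in Q(\Phi).
\]
For $n=N+1$, the last relation holds because $\sigma d^{N+1}=-\sigma\pi_Sx$.

Since $\|\sigma d^n\|_{Y_n}<\delta_n$ and $R$ is dense in $L$, there are $v_n\in\Phi$ with $Qv_n=\sigma d^n$ and $\|v_n\|_n<\delta_n$. Their sum $c$ satisfies $Qc=\sigma x=0$, so $c\in R$. By Lemma \ref{L:Null}(1) and \eqref{E:Delta}, we can choose $k$ such that all $v_n$ lie in $F_{p_k}$ and $c^{[k]}\in U$. Then
\[
x=\sum_{n\le N+1}\big(d^n-v_n^{[k]}\big)+c^{[k]} .
\]
The $n$th summand lies in $E_n$, and by \eqref{E:Between} its norm there is less than $2\delta_n$. So it lies in $2^{-n}U$, and $x\in2U$.

\subsection{Proof of item (C)}

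The space $H$ is the common kernel of the continuous functionals $z_{ji}\circ\sigma$ on $G$. By Lemma \ref{L:Sum} it is complete. We have $w^{[k]}\in H$ and $\lambda(w^{[k]})=1$ for every $k$. So $E$ is a hyperplane in $H$. For $d\in H$, the vectors $d-\lambda(d)w^{[k]}$ lie in $E$, and they tend to $d$ along $\F$ by Lemma \ref{L:Null}(2). Together with (B), this shows that $H$ is the completion of $E$.

The functional $\lambda$ is nonzero and has dense kernel, so it is discontinuous. It is bounded on bounded sets by \eqref{E:Lambda} and the regularity of $G$. Thus $H$ is not bornological.

Fix $k_0\in I$. The vectors $w^{[k_0]}-w^{[k]}$ form a bounded subset of $E_1$. Along $\F$ they converge in $H$ to $w^{[k_0]}\notin E$. Hence $E$ is not quasi-complete. For System I they form a Cauchy sequence with no limit in $E$.

\subsection{Proof of item (D)}

It suffices to prove that $\lambda$ is sequentially continuous on $H$, since its kernel $E$ is then sequentially closed in a complete space. Let $d^\nu\to0$ in $H$. By regularity of $G$, the sequence lies in some $G_{n_0}$. Put
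\[
\psi_n(d)=\sum_k\sum_{j>n}\sum_i|r_{kji}|,\qquad
\varphi_{n,m}(d)=\sum_{k:\,p_k>m}\sum_{j\le n}\sum_i|s_{kji}| .
\]
For $n\ge n_0$ and any $m$, formula \eqref{E:Lambda} gives
\begin{equation}\label{E:Three}
|\lambda(d^\nu)|\le\Big|\sum_{k:\,p_k\le m}\lambda_n(d^\nu_k)\Big|+\varphi_{n,m}(d^\nu)+\psi_n(d^\nu).
\end{equation}

Recall that $\|\cdot\|_{N,k}=\|\cdot\|_N$ when $p_k>N$, and that only blocks with $p_k>n$ contribute to $\psi_n$. It follows that
\[
\psi_n\le|\cdot|_N\quad(n\ge N),\qquad\varphi_{n,m}\le n\,|\cdot|_N\quad(m\ge N).
\]
Let $\ep>0$. Apply Lemma \ref{L:Hump}(2) to $(\psi_n)_n$, to choose $n\ge n_0$ with $\limsup_\nu\psi_n(d^\nu)<\ep$. Apply it again to $(\varphi_{n,m})_m$, to choose $m$ with $\limsup_\nu\varphi_{n,m}(d^\nu)<\ep$.

The functional $\lambda_n$ vanishes on $R_m$, and $F_m$ is finite-dimensional. So for each $N\ge m$ there is a constant $C$ such that
\[
|\lambda_n(x)|\le C\dist_N(x,R_m)\le C\|x\|_{N,k}\qquad(p_k\le m,\ x\in F_{p_k}).
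\]
Thus $d\mapsto\sum_{k:\,p_k\le m}\lambda_n(d_k)$ is continuous on $G$, and the first term on the right of \eqref{E:Three} tends to zero. We conclude that $\limsup_\nu|\lambda(d^\nu)|\le2\ep$.

\subsection{Proof of item (E)}

We first show that $\cG$ is regular. Let $B$ be bounded in $\cG$.

There is $n_0$ such that $r_{kji}=0$ on $B$ whenever $j>n_0$. Otherwise we could choose $d^m\in B$ and coordinate functionals $f_m=r_{k_mj_mi_m}$ with $j_m>m$ and $f_m(d^m)\ne0$. On each step only finitely many $f_m$ are nonzero. So $\sup_m m|f_m(\cdot)|/|f_m(d^m)|$ would be a continuous seminorm that is unbounded on $B$.

For each $j$, Lemma \ref{L:Hump}(1) with $\rho_m=\alpha_{m,j}$ gives $m_j$ such that $\alpha_{m_j,j}$ is bounded on $B$. Put
\[
n=\max\{n_0,m_1,\dots,m_{n_0}\}.
\]
If $j\le n_0$, then $\alpha_{n,j}\le\alpha_{m_j,j}$. If $j>n_0$, then $s_{kji}=z_{kji}$ on $B$, and blocks with $p_k\le m_j$ have nonzero entries only for $i\le m_j$. So on $B$ we have
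\[
\alpha_{n,j}^2\le\alpha_{m_j,j}^2+\sum_{i\le m_j}\beta_{ji}^2 .
\]
The seminorms $\beta_{ji}$ and $\gamma_p$ and the maps $d\mapsto d_k$ are continuous on $\cG$, hence bounded on $B$. Therefore $B$ is contained and bounded in $\cG_n$.

By \eqref{E:Steps}, the space $\cE$ is regular as well. Its steps are closed subspaces of countable products of Hilbert spaces, so their bounded sets are relatively weakly compact. Hence every bounded subset of $\cE$ is relatively weakly compact. Being barrelled, $\cE$ is reflexive, and in particular quasi-complete.

\subsection{Proof of item (F)}

Fix $k_0\in I$ and put $x_k=w^{[k_0]}-w^{[k]}\in\cE_1$. Along $\F$ these vectors converge blockwise to $w^{[k_0]}$. This vector lies in $\cG_1$ and has $\mu_1(w^{[k_0]})=1$, so by \eqref{E:Steps} it is not in $\cE$. It remains to show that $(x_k)$ is Cauchy in $\cE$ along $\F$.

Let $U$ be an absolutely convex neighborhood of zero in $\cE$. For each $n$ there is $h(n)\in\N$ such that $U$ contains every $d\in\cE_n$ satisfying
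\begin{equation}\label{E:Vanish}
\alpha_{n,j}(d)=\beta_{ji}(d)=\gamma_p(d)=0\quad\text{and}\quad d_{(p,q)}=0\qquad\text{for all }j,i,p,q\le h(n).
\end{equation}
Fix $j>h(1)$, and then $i>h(j)$. Let $k=(p,q)$ and $k'=(p',q')$ belong to
\[
\{(p,q):\ p\ge\max(j,i),\ q>h(p)\}\in\F .
\]
We check the pieces of \eqref{E:Key} in turn.
\begin{itemize}
\item The vector $a_{ji}^{[k]}-a_{ji}^{[k']}$ lies in $\cE_1$. Its entries are in row $j>h(1)$, and $p,p'>h(1)$. So it satisfies \eqref{E:Vanish} with $n=1$.
\item The vector $u_{ji}^{[k]}-u_{ji}^{[k']}$ lies in $\cE_j$. All its $s$-entries vanish, its $r$-entries are in column $i>h(j)$, and $p,p'>h(j)$. So it satisfies \eqref{E:Vanish} with $n=j$.
\item Since $c_{ji}\in R_p$, the vector $c_{ji}^{[k]}$ lies in $\cE_p$, and all the seminorms $\beta$ and $\gamma$ vanish on it. The seminorms $\alpha_{p,\cdot}$ do not involve the block $k$, and $q>h(p)$. So it satisfies \eqref{E:Vanish} with $n=p$. The same argument, with $n=p'$, applies to $c_{ji}^{[k']}$.
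\end{itemize}
All four vectors lie in $U$. By \eqref{E:Key}, $x_{k'}-x_k=w^{[k]}-w^{[k']}\in4U$.

\subsection{End of the proof}

Items (A)--(C) for System I give part (1), and items (C) and (D) for System II give part (2). Items (E) and (F) give part (3). In each case the required hyperplane is the kernel of an element of the completion that lies outside the space. \qed

\section{Proof of Theorem \ref{T:CK}}\label{S:CK}

Let $Z=\ind Z_n$ be the $\ell_2$ block sum of System I. Its steps are separable and reflexive, and it is regular and complete by Lemma \ref{L:Sum}.

In $K$ choose pairwise disjoint nonempty open sets $O_k$, $k\in\N$. Choose points $\eta_k\in O_k$, and continuous functions $\phi_k:K\to[0,1]$ that vanish outside $O_k$ and satisfy $\phi_k(\eta_k)=1$. By Lemma \ref{L:Null}(2), the series
\[
f_0=\sum_k\phi_k\,w^{[k]}
\]
converges uniformly, so $f_0\in C(K,Z)$.

We define a linear map $T:C(K,Z)\to\bigcup_nY_n$. Fix a free ultrafilter $\mathcal U$ on $\N$. Given $f$, use regularity to choose $n$ with $M=\sup_{\eta\in K}|f(\eta)|_n<\infty$. Let $x_k$ be the $k$th block of $f(\eta_k)$. Then $\dist_n(x_k,R_n)\le\|x_k\|_{n,k}\le M$, so there are $c_k\in R_n$ with $\|x_k-c_k\|_n\le M$. The entrywise limit $x=\lim_{\mathcal U}(x_k-c_k)$ exists and satisfies $\|x\|_n\le M$. Put $Tf=Qx$.

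Suppose that $n'\ge n$ and $c_k'\in R_{n'}$ are any other choices for which $(x_k-c_k')$ is bounded in $P_{n'}$. Then $(c_k-c_k')$ is bounded in the finite-dimensional space $R_{n'}$. So the two limits differ by an element of $R_{n'}\subset L$. Hence $T$ is well defined and linear, and
\begin{equation}\label{E:T}
\|Tf\|_{Y_n}\le\sup_{\eta\in K}|f(\eta)|_n .
\end{equation}

For $f=f_0$ we have $x_k=w$ for all $k$, so $Tf_0=y$. For $f=\phi\cdot d$ with $\phi\in C(K)$ and $d\in Z_n$, we have $\|x_k\|_{n,k}\le\|\phi\|_\infty\|d_k\|_{n,k}\to0$, so $Tf=0$. Thus $T$ vanishes on $C(K)\otimes Z$. This subspace is dense in $C(K,Z)$, as one sees using partitions of unity.

Suppose that $C(K,Z)$ is bornological. By \eqref{E:T} and regularity, $T$ maps each bounded set to a bounded subset of some $Y_n$. So each functional $z_{ji}\circ T$ is continuous, and hence zero. It follows that $Tf=g(f)y$ for a linear functional $g$. Since $y\ne0$ in every $Y_n$, the functional $g$ is bounded on bounded sets. So it too is continuous, and hence zero. This contradicts $Tf_0=y$. \qed

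\section{Proof of Theorem \ref{T:Positive}}\label{S:Positive}

Rescale the norms so that the closed unit balls $B_n$ of the steps increase. Let $X$ be the algebraic dual of $E^*$, with the topology of pointwise convergence. Then $E\subset\widehat E\subset X$.

The natural map $E_n^{**}\to X$ is continuous for the weak$^*$ topology of $E_n^{**}$. Its image $W_n$, with the quotient norm, is a Banach space. The unit ball $D_n$ of $W_n$ is the closure of $B_n$ in $X$, and is compact there.

The set $E\cap D_n$ is weakly bounded in $E$, so by regularity it is bounded in some $E_m$. Hence a sequence in $E\cap W_n$ that converges in $W_n$ also converges in $E_m$, with the same limit in $X$. So $E\cap W_n$ is closed in $W_n$. The Banach spaces
\[
V_n=W_n/(E\cap W_n)
\]
form an increasing sequence inside $X/E$, with contractive inclusions. Each $V_n$ is a quotient of $E_n^{**}/E_n$, and is therefore quasi-reflexive \cite{CY57}. The theorem follows from two claims.

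\begin{enumerate}[{\bf (A)}]
\item The linear functionals on $\bigcup_nV_n$ that are continuous on every $V_n$ separate points.
\item For every $\xi\in\widehat E$ and all positive numbers $(\ep_n)$, there is $N$ such that $\xi\in E+\sum_{n\le N}\ep_nD_n$.
\end{enumerate}

Indeed, by (B) the class of $\xi$ lies in $\bigcup_nV_n$. Given a functional $g$ as in (A) and $\ep>0$, apply (B) with $\ep_n\|g\|_{V_n^*}\le\ep2^{-n}$. This gives $|g(\xi+E)|\le\ep$. So every such $g$ vanishes on $\xi+E$, and (A) gives $\xi\in E$.

\subsection{Proof of item (A)}

For $m\ge n$, let $\Gamma_{n,m}$ be the norm closure in $V_n^*$ of the set of restrictions of elements of $V_m^*$. This subspace is total, so its annihilator in $V_n^{**}$ meets $V_n$ only at zero. Its codimension is therefore at most $\dim V_n^{**}/V_n<\infty$. The subspaces $\Gamma_{n,m}$ decrease with $m$, so they are eventually equal to a single total subspace $\Gamma_n$. Taking $m$ large for both $n$ and $n+1$, we see that restriction maps $\Gamma_{n+1}$ onto a dense subspace of $\Gamma_n$.

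The abstract Mittag-Leffler theorem states that if the linking maps of a projective sequence of Banach spaces have dense range, then the projective limit projects densely into each term (see \cite[\S3.2]{Wen03}). Hence the functionals in (A) restrict to a dense subset of each $\Gamma_n$. They therefore separate the points of each $V_n$.

\subsection{Proof of item (B)}

Let $U=\bigcup_N\sum_{n\le N}\ep_nB_n$, and choose $x\in E$ with $|\xi-x|\le1/2$ on $U^\circ$. Suppose that $\xi-x$ lies in none of the compact absolutely convex sets $\sum_{n\le N}\ep_nD_n$. By the Hahn--Banach theorem, there are $f_N\in E^*$ such that
\[
|f_N|\le1\ \text{ on }\sum_{n\le N}\ep_nB_n,\qquad|(\xi-x)(f_N)|>1 .
\]
The sequence $(f_N)$ is uniformly bounded on each $B_n$, so it is equicontinuous. It has a weak$^*$ cluster point $f$, and $f\in U^\circ$. Since $\xi-x$ is weak$^*$ continuous on equicontinuous sets, $|(\xi-x)(f)|\ge1$. This contradicts the choice of $x$. \qed

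\subsection{Comment}

The steps in Theorem \ref{T:Main}(1) and (2) cannot be quasi-reflexive, by Theorem \ref{T:Positive}. Those in Theorem \ref{T:Main}(3) cannot be Montel, by \cite{Wen96}. The steps in Theorem \ref{T:CK} are reflexive, but their construction uses finite-dimensional pieces of $\ell_1$. We do not know whether this can be avoided.

\begin{question}
Is $C(K,Z)$ bornological whenever $K$ is compact and $Z$ is an (LB)-space whose steps are Hilbert spaces?
\end{question}

\begin{thebibliography}{BDH86}

\bibitem[Ban32]{Ban32} S.~Banach, \emph{Th\'eorie des op\'erations lin\'eaires}, Warszawa, 1932.

\bibitem[BDH86]{BDH86} E.~Behrends, S.~Dierolf, P.~Harmand, On a problem of Bellenot and Dubinsky, \emph{Math. Ann.} 275 (1986), 337--339.

\bibitem[Bel82]{Bel82} S.~F.~Bellenot, The $J$-sum of Banach spaces, \emph{J. Funct. Anal.} 48 (1982), 95--106.

\bibitem[Bie88]{Bie88} K.~D.~Bierstedt, An introduction to locally convex inductive limits, in: \emph{Functional Analysis and its Applications (Nice, 1986)}, World Scientific, 1988, 35--133.

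\bibitem[BD89]{BD89} J.~Bonet, S.~Dierolf, On (LB)-spaces of Moscatelli type, \emph{Do\u{g}a Mat.} 13 (1989), 9--33.

\bibitem[CY57]{CY57} P.~Civin, B.~Yood, Quasi-reflexive spaces, \emph{Proc. Amer. Math. Soc.} 8 (1957), 906--911.

\bibitem[DL72]{DL72} W.~J.~Davis, J.~Lindenstrauss, On total nonnorming subspaces, \emph{Proc. Amer. Math. Soc.} 31 (1972), 109--111.

\bibitem[DD93]{DD93} S.~Dierolf, P.~Doma\'nski, Factorization of Montel operators, \emph{Studia Math.} 107 (1993), 15--32.

\bibitem[DS49]{DS49} J.~Dieudonn\'e, L.~Schwartz, La dualit\'e dans les espaces (F) et (LF), \emph{Ann. Inst. Fourier} 1 (1949), 61--101.

\bibitem[FW08]{FW08} L.~Frerick, J.~Wengenroth, (LB)-spaces of vector-valued continuous functions, \emph{Bull. London Math. Soc.} 40 (2008), 505--515.

\bibitem[Gro54]{Gro54} A.~Grothendieck, Sur les espaces (F) et (DF), \emph{Summa Brasil. Math.} 3 (1954), 57--123.

\bibitem[K\"ot69]{Kot69} G.~K\"othe, \emph{Topological Vector Spaces I}, Springer, 1969.

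\bibitem[Ku\v c01]{Kuc01} J.~Ku\v cera, Sequential completeness of LF-spaces, \emph{Czechoslovak Math. J.} 51 (2001), 181--183.

\bibitem[KM93]{KM93} J.~Ku\v cera, K.~McKennon, Quasi-incomplete regular LB-space, \emph{Internat. J. Math. Math. Sci.} 16 (1993), 675--678.

\bibitem[Lin71]{Lin71} J.~Lindenstrauss, On James's paper ``Separable conjugate spaces'', \emph{Israel J. Math.} 9 (1971), 279--284.

\bibitem[Mak63]{Mak63} B.~M.~Makarov, Some pathological properties of inductive limits of $B$-spaces (Russian), \emph{Uspekhi Mat. Nauk} 18 (1963), no.~3, 171--178.

\bibitem[Maz30]{Maz30} S.~Mazurkiewicz, Sur la d\'eriv\'ee faible d'un ensemble de fonctionnelles lin\'eaires, \emph{Studia Math.} 2 (1930), 68--71.

\bibitem[Mos90]{Mos90} V.~B.~Moscatelli, Strongly nonnorming subspaces and prequojections, \emph{Studia Math.} 95 (1990), 249--254.

\bibitem[Muj84]{Muj84} J.~Mujica, A completeness criterion for inductive limits of Banach spaces, in: \emph{Functional Analysis, Holomorphy and Approximation Theory II}, North-Holland, 1984, 319--329.

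\bibitem[Ost87]{Ost87} M.~I.~Ostrovskii, $w^*$-derived sets of transfinite order of subspaces of dual Banach spaces, \emph{Dokl. Akad. Nauk Ukrain. SSR Ser. A} (1987), no.~10, 9--12; English translation: arXiv:math/9303203.

\bibitem[Ost21]{Ost21} M.~I.~Ostrovskii, Weak$^*$ closures and derived sets for convex sets in dual Banach spaces, arXiv:2112.04670.

\bibitem[PB87]{PB87} P.~P\'erez Carreras, J.~Bonet, \emph{Barrelled Locally Convex Spaces}, North-Holland, 1987.

\bibitem[Sch83]{Sch83} J.~Schmets, \emph{Spaces of Vector-Valued Continuous Functions}, Lecture Notes in Math. 1003, Springer, 1983.

\bibitem[Sil21]{Sil21} Z.~Silber, Weak$^*$ derived sets of convex sets in duals of non-reflexive spaces, arXiv:2101.10684.

\bibitem[Vog92]{Vog92} D.~Vogt, Regularity properties of (LF)-spaces, in: \emph{Progress in Functional Analysis}, North-Holland, 1992, 57--84.

\bibitem[Weg25]{Weg25} S.-A.~Wegner, A homological approach to (Grothendieck's) completeness problem for regular LB-spaces, preprint, 2025.

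\bibitem[Wen96]{Wen96} J.~Wengenroth, Acyclic inductive spectra of Fr\'echet spaces, \emph{Studia Math.} 120 (1996), 247--258.

\bibitem[Wen03]{Wen03} J.~Wengenroth, \emph{Derived Functors in Functional Analysis}, Lecture Notes in Math. 1810, Springer, 2003.

\end{thebibliography}

\end{document}
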